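\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper,text={6in,9in},centering]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Theorem}{Theorem}[section]

\title[Minimal strong foliations in the $C^r$ topology]{Minimal strong foliations for partially hyperbolic diffeomorphisms in the $C^r$ topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Crovisier \& Potrie proved that, $C^1$ open and densely, a partially hyperbolic diffeomorphism with one dimensional center either has a trapping region or is robustly transitive. They asked whether their results hold in the $C^r$ topology. We give a positive answer, for all $r \le \infty$ and in all dimensions, for discretized Anosov flows and for orientation preserving skew products with circle fibers: open and densely there is a trapping region or both strong foliations are robustly minimal. We also prove a result that involves no perturbation. In each of the three classical families on three dimensional manifolds, every transitive and accessible diffeomorphism has a minimal strong foliation.
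\\

\noindent MSC 37C20, 37D30
\end{abstract}

\maketitle

\section{Introduction}

We study two classes of diffeomorphisms. One is modelled on the time one map of an Anosov flow and the other on the product
\begin{align}\label{e:prod}
(x,z) &\mapsto (A(x),z)
\end{align}
of a transitive Anosov diffeomorphism $A$ with the identity on the circle.

Bonatti \& D\'iaz \cite{BD} found robustly transitive diffeomorphisms arbitrarily close to \eqref{e:prod} and to time one maps of transitive Anosov flows. Our interest is in a stronger property, minimality of the strong stable and strong unstable foliations. It is a frequent hypothesis in the ergodic theory of these systems. Homburg \cite{Hom}, for instance, uses it to show that volume disintegrates into delta measures along center circles. The general results that provide minimality depend on perturbations that are small only in the $C^1$ topology.

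Throughout, $M$ is a closed connected manifold. We call a diffeomorphism $f$ of $M$ partially hyperbolic if there is an invariant splitting $TM = E^s\oplus E^c\oplus E^u$ into nontrivial bundles, with $\dim E^c=1$, so that for a suitable metric and all unit vectors $v^i \in E^i(x)$,
\[
|Df v^s| < \min\{1,|Df v^c|\} \le \max\{1,|Df v^c|\} < |Df v^u|.
\]
The strong foliations $W^s$, $W^u$ are tangent to $E^s$, $E^u$. A strong foliation is minimal if all its leaves are dense; then $f$ is topologically mixing. It is robustly minimal if it is minimal for all diffeomorphisms $C^1$ close to $f$. A trapping region is a nonempty open set $U\ne M$ with $f(\overline U)\subset U$.

Bonatti, D\'iaz \& Ures \cite{BDU}, see also \cite{HHU}, showed that one strong foliation is minimal for a $C^1$ open and dense set of robustly transitive partially hyperbolic diffeomorphisms. Under further assumptions, including a compact periodic center leaf, they obtained this for both foliations. The following theorem of Crovisier \& Potrie, which builds on work of Avila, Crovisier \& Wilkinson \cite{ACW}, does not assume robust transitivity.

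\begin{Theorem}[\cite{CP}]\label{t:cp}
There is a $C^1$ open and dense set of partially hyperbolic diffeomorphisms, each of which has a trapping region, or is a transitive Anosov diffeomorphism, or has two robustly minimal strong foliations. The corresponding statement holds among volume preserving diffeomorphisms.
\end{Theorem}

Question~1 in \cite{CP} asks whether this is true in the $C^r$ topology. We answer it for the following two classes. A partially hyperbolic diffeomorphism $f$ is a \emph{discretized Anosov flow} if $f(x)=\varphi_{\tau(x)}(x)$, where $\varphi$ is the unit speed flow along an oriented foliation tangent to $E^c$ and $\tau$ is continuous and positive. It is a \emph{skew product} if there is a continuous circle bundle $\pi: M\to N$, with fibers tangent to $E^c$, so that $\pi\circ f = A\circ\pi$ for a transitive Anosov diffeomorphism $A$ of $N$. Write $\mathcal D^r$ for the set of $C^r$ diffeomorphisms that are discretized Anosov flows, or skew products that preserve an orientation of $E^c$. This set is $C^1$ open, and its members need not be close to one of the models.

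\begin{Theorem}\label{t:cr}
Let $1\le r\le\infty$. There is a $C^1$ open and $C^r$ dense subset of $\mathcal D^r$ in which each diffeomorphism $f$ has precisely one of the following properties:
\begin{enumerate}[label=(\roman*)]
\item $f$ has a trapping region;
\item both strong foliations of $f$ are robustly minimal (in particular, $f$ is robustly topologically mixing).
\end{enumerate}
\end{Theorem}

\begin{Theorem}\label{t:vol}
Among the diffeomorphisms in $\mathcal D^\infty$ that preserve a given smooth volume, those with two robustly minimal strong foliations form a $C^1$ open and $C^\infty$ dense set.
\end{Theorem}

The closest earlier result in the $C^r$ topology is by Shi \& Wang \cite{SW}. Extending the closing lemma of Gan \& Shi \cite{GS}, they prove that chain transitivity implies transitivity for $C^r$ generic diffeomorphisms in a class that contains $\mathcal D^r$. Theorem~\ref{t:cr} replaces the residual set by an open and dense one, and transitivity by minimality of both foliations. Stable transitivity under smooth perturbations of time one maps of generic conservative Anosov flows in dimension three is treated by Tsujii \& Zhang \cite{TZ}. Yang \cite{Yang} obtains robust transitivity for accessible conservative diffeomorphisms with nonzero center exponent. Our proof needs a compact center leaf and an invariant orientation of $E^c$, and we do not answer the question of \cite{CP} outside $\mathcal D^r$.

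Minimality of one of the two foliations can be had without perturbing. Recall that $f$ is accessible if any two points are joined by a path made of finitely many arcs in strong leaves. This holds on a $C^1$ open and $C^r$ dense set \cite{BHHTU}. Further, $f$ is dynamically coherent if there are invariant foliations $W^{cs}$, $W^{cu}$ tangent to $E^s\oplus E^c$ and $E^c\oplus E^u$. They intersect in a center foliation $W^c$.

\begin{Theorem}\label{t:one}
Let $f$ be a $C^1$ partially hyperbolic diffeomorphism that is transitive, accessible and dynamically coherent. Assume one of the following properties.
\begin{enumerate}[label=(\roman*)]
\item\label{i:gps} In the universal cover, each leaf of $W^u$ meets each leaf of $W^{cs}$ exactly once, and each leaf of $W^s$ meets each leaf of $W^{cu}$ exactly once;
\item\label{i:qi} $\dim M=3$ and the lengths of $f^n(J)$, for $n\in\mathbb Z$ and arcs $J$ of length one in leaves of $W^c$, are uniformly bounded.
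\end{enumerate}
Then $W^s$ or $W^u$ is minimal.
\end{Theorem}

Property \ref{i:gps} holds for skew products over torus automorphisms and for partially hyperbolic diffeomorphisms of $\mathbb T^3$ isotopic to an Anosov automorphism \cite{HP}. Property \ref{i:qi} holds for discretized Anosov flows and skew products in dimension three. The product of $A$ with an irrational rotation shows that accessibility cannot be omitted. For earlier results without genericity assumptions, on uniqueness of the minimal set of a strong foliation, see \cite{HU,GM}.

Theorem~\ref{t:one} rests on a general result. Say that $W^s$ and $W^u$ are jointly integrable at $z$ if the local stable manifold of $w$ meets the local unstable manifold of $v$, for all $w\in W^u(z)$ and $v\in W^s(z)$ close to $z$ in these leaves.

\begin{Theorem}\label{t:general}
Let $f$ be a transitive and accessible $C^1$ partially hyperbolic diffeomorphism. Then $W^s$ or $W^u$ is minimal, or there is a strong leaf at every point of which $W^s$ and $W^u$ are jointly integrable.
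\end{Theorem}

On some manifolds all assumptions of Theorem~\ref{t:one} but transitivity are automatic.

\begin{Proposition}
A $C^1$ partially hyperbolic diffeomorphism of a three dimensional nilmanifold other than $\mathbb T^3$ is transitive if and only if one of its strong foliations is minimal.
\end{Proposition}

\begin{proof}
By \cite{HP} it is an accessible and dynamically coherent skew product. Apply Theorem~\ref{t:one}.
\end{proof}

We close the introduction with the ideas of the proofs and their origins. The mechanism shares ingredients with that of \cite{Hom}. There a periodic center circle with Morse-Smale dynamics squeezes center intervals, and a minimal strong unstable foliation delivers them to any prescribed strip of strong stable leaves. Only the projection along strong stable leaves matters for the further dynamics. In \cite{Hom} this yields contraction of almost an entire circle. We use similar ingredients to produce minimality (Lemma~\ref{l:squeeze}) and expansion (Lemma~\ref{l:key}). For the latter, an unstable leaf is delivered very close to the strong stable manifold of an attracting point on the circle, and is then released along a repelling point. This needs a heteroclinic connection, which we create by pushing along the center direction as in \cite{GS,SW}. That an irrational ratio of the center exponents in such a cycle has robust consequences is an idea from Li \& Turaev \cite{LT}. A criterion of Pujals \& Sambarino \cite{PS} then makes minimality robust. For Theorems~\ref{t:one} and~\ref{t:general} we show that an invariant union of unstable leaves and an invariant union of stable leaves, both compact, are always nested. Center arcs joining such sets are also used in \cite{BDU}.

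\section{Proofs of the results on minimal strong foliations}

Write $W^s_r(x)$ for the closed disc of radius $r$ about $x$ in $W^s(x)$. For a set $K$, write $W^s_r(K)$ and $W^s(K)$ for the unions over $x\in K$. Similar notation is used for the other foliations. A \emph{center arc} is an arc in a leaf of $W^c$ if $f$ is dynamically coherent, and any arc tangent to $E^c$ otherwise. The length of an arc $J$ is $|J|$, and $D^cf^n(x)$ is the norm of $Df^n$ on $E^c(x)$. If $E^c$ is oriented, $e^c$ is its positive unit vector field. Each lemma below has a counterpart for $f^{-1}$, which we use without comment.

We choose the metric so that the three bundles are almost orthogonal. Around each $y\in M$ take coordinates $x=(x^s,x^c,x^u)$, centered at $y$, in which the splitting at $y$ is the coordinate splitting. There is $r_0>0$ so that, within distance $10r_0$ of $y$, the metric is almost Euclidean, and strong plaques and center arcs are graphs of slope at most $\frac1{100}$ over the respective coordinate spaces. Let $x,x'$ be within $2r_0$ of $y$. By the contraction principle there are unique points $a\in W^s_{loc}(x)$ and $b\in W^u_{loc}(x')$ with $a^s=b^s$ and $a^u=b^u$. They lie within $\frac32 d(x,x')$ of $x$ and $x'$, respectively, along these plaques. Put $\Delta(x,x')=a^c-b^c$. The function $\Delta$ is continuous, it vanishes precisely if the two plaques meet, and
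\begin{align}\label{e:delta}
\left|\Delta(x,x')-(x^c-x'^c)\right| &\le \tfrac1{20}\, d(x,x').
\end{align}

\begin{Lemma}\label{l:cross}
A center arc of length $r\le r_0$ with midpoint within $r/10$ of $y$ meets both $W^s_r(W^u_r(y))$ and $W^u_r(W^s_r(y))$.
\end{Lemma}

\begin{proof}
By \eqref{e:delta}, each of the functions $\Delta(\cdot,y)$ and $\Delta(y,\cdot)$ has opposite signs at the two endpoints of the arc.
\end{proof}

A \emph{$u$-lamination} is a nonempty compact union of leaves of $W^u$, and likewise for $s$. An invariant $u$-lamination is \emph{$f$-minimal} if it contains no smaller invariant $u$-lamination. We call $W^u$ \emph{dynamically minimal} if $M$ is $f^k$-minimal for all $k\ge1$. The next lemma is standard.

\begin{Lemma}\label{l:return}
Let $\Lambda$ be an $f$-minimal $u$-lamination, $O$ an open set that meets $\Lambda$, and $\rho>0$. There is $n_0$ so that for each $z\in\Lambda$, $f^j(W^u_\rho(z))$ meets $O$ for some $0\le j\le n_0$.
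\end{Lemma}

\begin{proof}
The closure of $W^u(\omega(z))$ is an invariant $u$-lamination in $\Lambda$, so it equals $\Lambda$. Hence $W^u_R(x)$ meets $O$ for some $x\in\omega(z)$ and $R>0$. If $j$ is large and $f^j(z)$ is close to $x$, then $f^j(W^u_\rho(z))\supset W^u_R(f^j(z))$ meets $O$. The same $j$ works for points near $z$, and $\Lambda$ is compact.
\end{proof}

Say that $f$ \emph{squeezes} if there are center arcs $J_i$ of one fixed length $r>0$ and integers $n_i\ge0$ with $|f^{n_i}(J_i)|\to0$. A different passage from dynamical minimality to minimality than the following one is in \cite{ACW}.

\begin{Lemma}\label{l:squeeze}
If $W^u$ is dynamically minimal and $f$ squeezes, then $W^u$ is minimal.
\end{Lemma}

\begin{proof}
We may take $r\le r_0$. Consider the strips $S_i=W^s_r(J_i)$. As $n_i\to\infty$, we may assume that the sets $f^{n_i}(S_i)$ converge to a point $z$ and that the midpoints of $J_i$ converge to a point $y$. Let $O$ be the open ball of radius $r/20$ about $y$. By Lemma~\ref{l:cross}, for large $i$ each unstable leaf that meets $O$ meets $S_i$. By Lemma~\ref{l:return} there is $j$ so that $f^j(W^u(z'))$ meets $O$ for all $z'$ near $z$. So for large $i$ and $k=n_i+j$, the family of unstable leaves that meet $S_i$ is mapped into itself by $f^k$.

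Lemma~\ref{l:return} for $f^k$ now gives $n_0$ so that $f^{kn_0}$ maps every unstable leaf into this family. As $f^{kn_0}$ permutes the leaves, every unstable leaf meets $S_i$. For the same reason every unstable leaf meets $f^{n_i}(S_i)$. Therefore $z$ lies in the closure of each unstable leaf. The intersection of all these closures is thus an invariant $u$-lamination, and equals $M$.
\end{proof}

We turn to Theorems~\ref{t:cr} and~\ref{t:vol}, and first collect the known facts that we need for $f\in\mathcal D^\infty$. Write $z+\sigma$ for the point at signed distance $\sigma$ from $z$ along $W^c(z)$.

\begin{enumerate}[label=(F\arabic*)]
\item\label{f:leaf} The class $\mathcal D^\infty$ is $C^1$ open. Its members are dynamically coherent and plaque expansive, with $W^{cs}(x)=W^s(W^c(x))$ and $W^{cu}(x)=W^u(W^c(x))$ \cite{Mar,BB}. Hence structural stability of the center foliation \cite[Theorems~6.8 and~7.1]{HPS} applies. Fix a smooth bundle $E'$ close to $E^s\oplus E^u$. For $f'$ near $f$ there is a homeomorphism $h$ that maps center leaves of $f$ to those of $f'$, with $h(z)\in\exp_z(E'(z))$ and with $h^{-1}f'h(z)$ in the local center leaf of $f(z)$. It depends continuously on $f'$ and is the identity for $f'=f$.

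\item\label{f:shadow} For $\delta>0$, each pseudo-orbit $(x_j)_{j\in\mathbb Z}$ with small enough jumps is $\delta$-shadowed by a sequence $(z_j)$ with $z_{j+1}\in W^c_\delta(f(z_j))$, see \cite[Section~7A]{HPS} and \cite{KT}.

\item\label{f:dense} If $f$ has no trapping region, then compact periodic center leaves are dense. For each such leaf $C$, the sets $W^s(C)$ and $W^u(C)$ are dense leaves of $W^{cs}$ and $W^{cu}$. So every unstable disc meets $W^s(C)$ and every stable disc meets $W^u(C)$. For skew products this follows from transitivity of $A$. For a discretized Anosov flow, $\varphi$ is a topological Anosov flow \cite{Mar}. It is transitive, since the local strong stable manifolds of a proper attractor would form a trapping region for $f$.

\item\label{f:hol} The bundle $E^c$ is H\"older continuous. For $y\in W^s(x)$, sliding along strong stable leaves defines a local holonomy map from $W^c(x)$ to $W^c(y)$. It is $C^1$ \cite{PSW,BW}, preserves orientation and commutes with $f$. Its derivative at $x$ is $\prod_{n\ge0} D^cf(f^n(x))/D^cf(f^n(y))$. The product converges uniformly, and is continuous in $(x,y)$, as long as the distance from $x$ to $y$ in the leaf is bounded. The same holds for unstable holonomies, using $f^{-1}$.
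\end{enumerate}

A compact periodic center leaf $C$ is normally hyperbolic. It therefore persists under perturbation, and the orbit of its continuation is the maximal invariant set in a fixed neighborhood \cite{HPS}. We keep the same names for continuations of $C$ and of hyperbolic periodic points. A hyperbolic periodic point is called attracting or repelling according to its behavior along $E^c$. Recall also that, $M$ being connected, all iterates of a diffeomorphism without trapping region are chain transitive.

A diffeomorphism has \emph{property SH} if there are $c>0$ and $\mu>1$ so that each disc $W^u_1(z)$ contains a point $y$ with $D^cf^n(f^m(y))\ge c\mu^n$ for all $m,n\ge0$.

\begin{Proposition}[\cite{PS}]\label{p:sh}
Property SH is $C^1$ open. If $f$ has property SH and $W^s$ is minimal, then $W^s$ is robustly minimal.
\end{Proposition}

The next two lemmas are versions, suited to our purpose, of the perturbation technique of \cite{GS,SW}. Let $X$ be a smooth vector field whose component along $E^c$ is $X^ce^c$ with $X^c\ge1$. Write $X_\theta$ for its flow and $f_\theta=X_\theta\circ f$.

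\begin{Lemma}\label{l:push}
Let $f\in\mathcal D^\infty$. The homeomorphisms $h_\theta$ given by \ref{f:leaf} for $f_\theta$ can be chosen so that $g_\theta=h_\theta^{-1}f_\theta h_\theta$ satisfies
\[
g_\theta(z)=f(z)+\sigma_\theta(z), \qquad \sigma_\theta(z)/\theta\ge\tfrac12,
\]
for all $z \in M$ and all small $\theta\ne0$.
\end{Lemma}

\begin{proof}
Take $E'$ so that $|v^c|\le\varepsilon(|v^s|+|v^u|)$ for $v\in E'$. Write $h_\theta(z)=\exp_z v(z)$ and $\sigma=\sigma_\theta$. With supremum norms, $\eta=\|v\|+\|\sigma\|+|\theta|$ tends to zero with $\theta$. Expanding $f_\theta h_\theta(z)=h_\theta g_\theta(z)$ at $f(z)$ gives
\begin{align}\label{e:first}
Df\,v(z)+\theta X(f(z)) &= \sigma(z)e^c(f(z))+v(g_\theta(z))+o(\eta),
\end{align}
uniformly in $z$. Here $v(g_\theta(z))$ is moved to $f(z)$ by parallel transport, which changes its three components by $o(\eta)$.

Let $\nu<1$ bound the norms of $Df$ on $E^s$ and of $Df^{-1}$ on $E^u$. As $g_\theta$ is onto, the stable and unstable components of \eqref{e:first} give $\|v^i\|\le\nu\|v^i\|+|\theta|\,\|X^i\|+o(\eta)$ for $i=s,u$. So $\|v^s\|+\|v^u\|\le L|\theta|+o(\eta)$, with $L$ independent of $\varepsilon$. The center component now gives
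\[
|\sigma(z)-\theta X^c(f(z))|\le\varepsilon(1+\|Df\|)L|\theta|+o(\eta).
\]
It follows that $\eta=O(|\theta|)$. Take $\varepsilon$ with $\varepsilon(1+\|Df\|)L<\frac14$.
\end{proof}

\begin{Lemma}\label{l:connect}
Suppose $f\in\mathcal D^\infty$ has no trapping region, and let $p$ be an attracting periodic point.
\begin{enumerate}[label=(\roman*)]
\item\label{i:open} For each nonempty open set $O$ there are arbitrarily small $\theta$ so that $W^u(p)$ meets $O$ for $f_\theta$;
\item\label{i:cycle} for each repelling periodic point $q$ there are arbitrarily small $\theta$ so that $W^u(p)$ meets $W^s(q)$ for $f_\theta$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $y\in O$ in case \ref{i:open} and $y=q$ in case \ref{i:cycle}. Let $k$ be a period of $p$, and in case \ref{i:cycle} also of $q$. Fix a small $\theta_0>0$ and then a small $\delta<\theta_0/2$. By chain transitivity of $f^k$ there are pseudo-orbits with arbitrarily small jumps that satisfy $x_j=f^j(p)$ for $j\le0$ and $x_{n+j}=f^j(y)$ for $j\ge0$, where $n$ is a positive multiple of $k$. Let $(z_j)$ be given by \ref{f:shadow}.

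Parametrize $W^c(z_j)$ by $\mathbb R$, using arc length from $z_j$. Points are compared in these parametrizations, in which $g_\theta$ acts by increasing homeomorphisms. By Lemma~\ref{l:push},
\begin{align}\label{e:order}
g_{-\theta_0}(z_j) &\le z_{j+1}\le g_{\theta_0}(z_j), \qquad j\in\mathbb Z.
\end{align}

There are $\rho>0$ and $\ell<1$, independent of $\theta_0$ and $\delta$, with the following properties for small $\theta$. On the ball of radius $3\rho$ about $p$ we have $D^cf^k_\theta\le\ell$. A point whose backward $f_\theta^k$ orbit stays in this ball lies in the unstable manifold of $p$, which is the strong unstable leaf of $p$ since $p$ is attracting. Let $I_i=W^c_\rho(z_{-ik})$, $i\ge0$. For $\theta_0,\delta$ small and $|\theta|\le\theta_0$ we have $g_\theta^k(I_{i+1})\subset I_i$, and the center arcs $h_\theta(I_i)$ of $f_\theta$ lie in the ball. So $f_\theta^{ik}h_\theta(I_i)$ has length $O(\ell^i)$, uniformly in $\theta$. Hence
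\[
a_\theta=\lim_{i\to\infty}g_\theta^{ik}(z_{-ik})\in I_0
\]
exists and is continuous in $\theta$, and $h_\theta(a_\theta)\in W^u(p)$ for $f_\theta$. By \eqref{e:order},
\[
g^n_{-\theta_0}(a_{-\theta_0})\le z_n\le g^n_{\theta_0}(a_{\theta_0}).
\]
So $g_\theta^n(a_\theta)=z_n$ for some $|\theta|\le\theta_0$. Then $W^u(p)$ contains the point $h_\theta(z_n)$, which is close to $y$. This proves \ref{i:open}.

In case \ref{i:cycle} the same argument in backward time shows that $b_\theta=\lim_{i\to\infty} g_\theta^{-ik}(z_{n+ik})$ is continuous in $\theta$, with $h_\theta(b_\theta)\in W^s(q)$. By \eqref{e:order}, $b_{\theta_0}\le z_n\le b_{-\theta_0}$. So $g^n_\theta(a_\theta)=b_\theta$ for some $|\theta|\le\theta_0$.
\end{proof}

Let $\mathcal V$ be the interior, in $\mathcal D^\infty$, of the set of diffeomorphisms without trapping region. The use of a Morse-Smale circle in the following lemma goes back to \cite{BD,BDU}.

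\begin{Lemma}\label{l:generic}
Each nonempty open subset of $\mathcal V$ contains a nonempty open set $\mathcal W$ so that
\begin{enumerate}[label=(\roman*)]
\item\label{i:ms} for some $k$, each $f\in\mathcal W$ has a center circle $C=f^k(C)$ on which $f^k$ is Morse-Smale, with all periodic points fixed;
\item\label{i:res} both strong foliations are minimal for $f$ in a residual subset of $\mathcal W$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Take a periodic center circle $C$ from \ref{f:dense}. If its rotation number is irrational, it is strictly larger for $f_\theta$ with $\theta>0$ small, by Lemma~\ref{l:push}. So it is rational for arbitrarily small $\theta$, and we may assume that $C$ contains a periodic point. A local perturbation makes this point hyperbolic. It then persists, and remains on $C$ by local maximality. The Kupka-Smale theorem now gives an open set $\mathcal W$ as in \ref{i:ms}.

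Let $q\in C$ be repelling. We claim that, open and densely in $\mathcal W$, the strong unstable leaf $W^u(q)$ meets the stable manifold of an attracting point of $C$. Such an intersection is transverse, which gives openness. By \ref{f:dense} there is $x\ne q$ in $W^u(q)\cap W^s(t)$ for some $t\in C$. We are done unless $t$ is a repelling fixed point of $f^k$. In that case take a small closed ball $B$ about $x$, disjoint from the orbit of $C$ and from the rest of the orbit of $x$. If $x'\ne x$ in $W^c(x)$ is close enough to $x$, its forward orbit does not return to $B$ and converges to the orbit of an attracting point of $C$. Replace $f$ by $\psi\circ f$, where $\psi$ is supported in $B$, is close to the identity and maps $x$ to $x'$. Then $x'\in W^u(q)$, and the claim follows.

By Lemma~\ref{l:connect}\ref{i:open}, applied to a countable basis of open sets, the leaves $W^u(p)$ of all attracting $p\in C$ are dense for $f$ in a residual subset of $\mathcal W$. Take such an $f$ that also satisfies the claim for all repelling $q\in C$. A $u$-lamination that is invariant under an iterate of $f$ meets $W^s(C)$, so it contains a periodic point of $C$. By the claim it contains an attracting one, so it equals $M$. Thus $W^u$ is dynamically minimal. An arc of $C$ around an attracting point is squeezed, and Lemma~\ref{l:squeeze} shows that $W^u$ is minimal. The same reasoning applies to $W^s$.
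\end{proof}

Fix an attracting point $p$ and a repelling point $q$ on $C$. Let $U_p$ be the open arc of $C$ from $p$ to the next periodic point in the positive direction, and define $U_q$ likewise. Write $\lambda=D^cf^k(p)<1$ and $\gamma=D^cf^k(q)>1$. The following lemma is the main step towards Theorem~\ref{t:cr}.

\begin{Lemma}\label{l:key}
Suppose $f\in\mathcal W$ has the following properties:
\begin{enumerate}[label=(\roman*)]
\item\label{k:1} every strong unstable leaf meets $W^s(U_p)$;
\item\label{k:2} the strong stable leaf $W^s(p)$ meets $W^u(U_q)$;
\item\label{k:3} $W^u(p)$ meets $W^s(q)$;
\item\label{k:4} $\ln\lambda/\ln\gamma$ is irrational.
\end{enumerate}
Then $f$ has property SH.
\end{Lemma}

\begin{proof}
Write $F=f^k$. As $F$ is $C^{1+\alpha}$ on $C$, there are $C^1$ coordinates $t\in[0,\infty)$ on $\{p\}\cup U_p$ and $s\in[0,\infty)$ on $\{q\}\cup U_q$ in which $F(t)=\lambda t$ and $F(s)=\gamma s$. Let $x\in W^s(t)$ with $t\in U_p$. The stable holonomy to $C$ maps a vector $w\in E^c(x)$ to a multiple of $t\partial_t$, which we write as $\kappa(w)\,t\partial_t$. Observe that
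\begin{align}\label{e:kappa}
\kappa(DF\,w) &= \kappa(w).
\end{align}
Abbreviate $\kappa(x)=\kappa(e^c(x))>0$.\\

\noindent{\em Step 1}. We show that for $x\in W^s(U_p)$ and $s\in U_q$ there are $x_i\to x$ in $W^u(x)$ and $n_i\to\infty$ with
\begin{align}\label{e:release}
F^{n_i}(x_i)\to s, &\qquad DF^{n_i}e^c(x_i)\to\kappa(x)\,s\partial_s.
\end{align}
Take $e\in W^u(p)\cap W^s(q)$. Let $H$ be the unstable holonomy from a neighborhood of $p$ in $C$ to $W^c(e)$. Let $\phi$ be $H$ followed by the stable holonomy from $W^c(e)$ to $C$. In our coordinates $\phi(0)=0$ and $a=\phi'(0)>0$.

Let $x\in W^s(t)$ and let $T\subset U_p$ be a compact arc with $t$ in its interior. For large $i$ the center arc $T_i=F^{-i}HF^i(T)$ is defined. It is the image of $T$ under an unstable holonomy along paths whose lengths go to zero. For a suitable $R$ the center stable strip $W^s_R(T)$ crosses $W^u(x)$ transversally at $x$. So $W^s_R(T_i)$ meets $W^u(x)$ in points $x_i\to x$. The stable holonomy to $T_i$, followed by the unstable holonomy to $T$, maps $e^c(x_i)$ to a vector $v_i\partial_t$ at a point $t_i$. By \ref{f:hol}, $t_i\to t$ and $v_i\to\kappa(x)t$.

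Holonomies commute with $F$. Therefore $F^i(x_i)$ lies in the strong stable leaf of $\phi(\lambda^it_i)$, at a bounded distance in this leaf. For $m\ge0$, the stable holonomy to $C$ maps $F^{i+m}(x_i)$ and $DF^{i+m}e^c(x_i)$ to
\begin{align*}
\gamma^m\phi(\lambda^it_i) &= a\lambda^i\gamma^m t\,(1+o(1)),\\
\gamma^m\phi'(\lambda^it_i)\lambda^iv_i\,\partial_s &= \kappa(x)\,a\lambda^i\gamma^m t\,(1+o(1))\,\partial_s,
\end{align*}
where $o(1)$ refers to $i\to\infty$. By \ref{k:4} there are, along a subsequence, integers $m_i\to\infty$ with $a\lambda^i\gamma^{m_i}t\to s$. With $n_i=i+m_i$, the stable distance from $F^{n_i}(x_i)$ to $C$ goes to zero. This gives \eqref{e:release}.\\

\noindent{\em Step 2}. We show that for $x\in W^s(U_p)$, the function $\kappa$ is unbounded on the points of $W^s(U_p)$ in any neighborhood of $x$ in $W^u(x)$.

By \ref{k:2}, $W^u(s_0)$ meets $W^s(p)$ for some $s_0\in U_q$. An unstable holonomy followed by a stable one gives a local $C^1$ map $\chi$ of $C$ with $\chi(s_0)=0$ and $\chi'>0$. Take $s$ slightly larger than $s_0$. Then $W^u(s)$ crosses $W^s(U_p)$ transversally in a point $y\in W^s(\chi(s))$. Take $x_i$, $n_i$ from Step~1 for this $s$. The leaves $W^u(F^{n_i}(x_i))$ meet $W^s(U_p)$ in points $y_i\to y$, at bounded unstable distance from $F^{n_i}(x_i)$ and bounded stable distance from $C$. The points $x_i'=F^{-n_i}(y_i)$ lie in $W^s(U_p)$ and converge to $x$ in $W^u(x)$.

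The derivative of the unstable holonomy from $x_i$ to $x'_i$ goes to one. So, up to a factor that goes to one, $DF^{n_i}e^c(x'_i)$ is the holonomy image of $DF^{n_i}e^c(x_i)$. From \eqref{e:kappa}, \eqref{e:release} and \ref{f:hol} we obtain
\[
\kappa(x'_i)=\kappa\left(DF^{n_i}e^c(x'_i)\right)\to\kappa(x)\,\frac{s\chi'(s)}{\chi(s)}.
\]
The right hand side goes to infinity as $s$ decreases to $s_0$.\\

\noindent{\em Step 3}. By \ref{k:1}, transversality and compactness, all unstable discs of some large radius meet $W^s(U_p)$. This set is $F$-invariant, so every unstable disc meets it. Step~2, followed by Step~1 with a fixed $s$, now shows
\begin{align}\label{e:unb}
\sup\{D^cf^n(x) : x\in W^u_\rho(z),\ n\ge1\} &= \infty
\end{align}
for all $z\in M$ and $\rho>0$.

Take $\rho=1-\nu$, with $\nu<1$ a bound for $Df^{-1}$ on $E^u$. By H\"older continuity of $D^cf$ there is $K$ so that $D^cf^n(x)\le K D^cf^n(x')$ whenever $n \ge 0$ and $f^n(x')\in W^u_1(f^n(x))$. By \eqref{e:unb} and compactness there is $n_0$ so that each $z$ has a point $x(z)\in W^u_\rho(z)$ and an integer $1\le n(z)\le n_0$ with $D^cf^{n(z)}(x(z))>2K$. Given $z_0$, put $z_{j+1}=f^{n(z_j)}(x(z_j))$ and $m_j=n(z_0)+\dots+n(z_{j-1})$. The points $f^{-m_j}(z_j)$ converge to a point $y$, and $f^{m_j}(y)\in W^u_1(z_j)$ for all $j \ge 0$ because $\rho(1+\nu+\nu^2+\cdots)=1$. Hence $D^cf^{n(z_j)}(f^{m_j}(y))\ge2$ for all $j$. As $n(z_j)\le n_0$, this is property SH.
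\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:cr}]
The two properties are $C^1$ open and exclude each other. Since $\mathcal D^\infty$ is dense in $\mathcal D^r$, it suffices to find a diffeomorphism with two robustly minimal strong foliations in each set $\mathcal W$ from Lemma~\ref{l:generic}.

Take $f\in\mathcal W$ with both foliations minimal. Then \ref{k:1} and \ref{k:2} of Lemma~\ref{l:key} hold. By transversality and compactness they hold in a neighborhood of $f$. Lemma~\ref{l:connect}\ref{i:cycle} gives a small perturbation, again called $f$, with a point $e\in W^u(p)\cap W^s(q)$.

Take smooth coordinates $(x^s,x^c,x^u)$ centered at $q$ and adapted to the splitting at $q$, in which $W^s_{loc}(q)=\{x^c=0,x^u=0\}$. Let $\beta$ be a bump function that equals one near $q$. We take its support so small that it avoids the orbit of $p$ and the rest of the orbit of $q$, and meets the orbit of $e$ only in $W^s_{loc}(q)$. Replace $f$ by $\psi\circ f$, where
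\[
\psi(x)=(x^s,(1+\varepsilon\beta(x))x^c,x^u).
\]
The orbits of $p$, $q$ and $e$ and the number $\lambda$ do not change, while $\gamma$ is strictly increasing in $\varepsilon$. For suitable small $\varepsilon$ all assumptions of Lemma~\ref{l:key} hold.

By Proposition~\ref{p:sh}, property SH holds on a nonempty open subset of $\mathcal W$. Repeating the argument for the inverse inside this subset gives a nonempty open set on which both $f$ and $f^{-1}$ have property SH. By Lemma~\ref{l:generic}\ref{i:res} it contains a diffeomorphism with both foliations minimal. By Proposition~\ref{p:sh} both are robustly minimal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:vol}]
Volume preserving diffeomorphisms have no trapping region. So we only need to check that the perturbations above can be made volume preserving. This is standard for the local perturbations in Lemma~\ref{l:generic}, and the Kupka-Smale theorem holds since $\dim M\ge3$ \cite{Rob}. In the last perturbation take coordinates in which the volume is Euclidean. Let $\psi$ be the time $\varepsilon$ map of the Hamiltonian $\beta(x)x^cx^u_1$ in the variables $(x^c,x^u_1)$. It fixes $W^s_{loc}(q)$ pointwise, respects the splitting at $q$ and changes $\gamma$.

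It remains to choose $X$ divergence free, compare \cite{GS}. By \ref{f:dense}, each point lies on a smooth embedded circle that is positively transverse to $E^s\oplus E^u$, obtained by slightly deforming a compact center leaf. A thin tubular neighborhood has coordinates $(\xi,y)$, with $(\xi+1,y)$ identified with $(\xi,Qy)$ for an orthogonal map $Q$, in which $\partial_\xi$ is positively transverse to $E^s\oplus E^u$. If the volume has density $\varrho$ and $b \ge 0$ is a bump function, then $b(|y|)\varrho^{-1}\partial_\xi$ is divergence free. A multiple of a finite sum of such vector fields serves as $X$.
\end{proof}

In the remainder $f$ is a transitive and accessible $C^1$ partially hyperbolic diffeomorphism, and no perturbations are made. We start with a reduction, based on an argument of Brin \cite{Brin}.

\begin{Lemma}\label{l:brin}
To prove Theorems~\ref{t:one} and~\ref{t:general} we may assume that $f$ preserves an orientation of $E^c$ and that all products $f^k\times\dots\times f^k$, $k\ne0$, are transitive.
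\end{Lemma}

\begin{proof}
Call a point recurrent if it is so in both time directions. Brin's argument shows that accessibility and density of recurrent points imply transitivity. Namely, an invariant open set contains the stable and unstable leaves of its recurrent points. Its closure is therefore a union of stable leaves and a union of unstable leaves, so it is empty or everything. The argument uses only continuity of the two foliations and contraction along their leaves.

If $x$ has dense forward and backward orbits, the points $(f^{i_1}(x),\dots,f^{i_m}(x))$ are dense in $M^m$ and recurrent for $f^k\times\dots\times f^k$. The product foliations are accessible. So these products are transitive.

If $E^c$ is orientable, replace $f$ by $f^2$. Otherwise lift $f$ to the connected double cover of orientations of $E^c$; the natural lift preserves the orientation there. Recurrent points lift to recurrent points. If the lift were not accessible, there would be two accessibility classes, exchanged by the deck transformation. They are countable unions of compact sets, so they would have interior points. They would then both be open, contradicting connectedness. So the lift is accessible and transitive. The other assumptions of the theorems pass to the lift, and the conclusions pass back.
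\end{proof}

\begin{Lemma}\label{l:nest}
If $\Lambda$ is an invariant $u$-lamination and $\Lambda'$ is an invariant $s$-lamination, then $\Lambda\subset\Lambda'$ or $\Lambda'\subset\Lambda$.
\end{Lemma}

\begin{proof}
Suppose $y\in\Lambda\setminus\Lambda'$ and $y'\in\Lambda'\setminus\Lambda$. Take $r\le r_0$ so that $d(y,\Lambda')$ and $d(y',\Lambda)$ exceed $3r$. Let $U$ be the set of endpoints of positively oriented center arcs that start in $W^s_r(\Lambda)$ and avoid $W^u_r(\Lambda')$. The set $W^s_r(\Lambda)$ is forward invariant and $W^u_r(\Lambda')$ is backward invariant, so $f(U)\subset U$.

Let $V$ be the open ball of radius $r/100$ about the point $(0,r/2,0)$ in the coordinates at $y$, with $x^c$ increasing in the positive direction. Define $V'$ likewise at $y'$. A positively oriented center arc of length $r$ that ends in $V$ has its midpoint within $r/10$ of $y$. It meets $W^s_r(\Lambda)$ by Lemma~\ref{l:cross}, and avoids $W^u_r(\Lambda')$ by the choice of $r$. So $V\subset U$. A positively oriented center arc from $W^s_r(\Lambda)$ to $V'$ is longer than $r$. By Lemma~\ref{l:cross} its last piece of length $r$ meets $W^u_r(\Lambda')$. So $V'\cap U=\emptyset$. No forward iterate of $V$ meets $V'$, contradicting transitivity.
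\end{proof}

\begin{Lemma}\label{l:nosqueeze}
If $f$ does not squeeze, then $W^s$ is minimal.
\end{Lemma}

\begin{proof}
Let $0<\varepsilon\le r_0$. There is $\delta\le\varepsilon$ so that all backward iterates of center arcs of length $\delta$ are shorter than $\varepsilon$. If $d(x,y)<\delta/10$, a center arc of length $\delta$ with midpoint $y$ meets $W^u_\delta(W^s(x))$ by Lemma~\ref{l:cross}. So $f^{-n}(y)$ is within $2\varepsilon$ of $W^s(f^{-n}(x))$ for all $n\ge0$. By Lemma~\ref{l:brin} there is a single $n\ge0$ so that $f^{-n}$ maps each ball of radius $\delta/10$ to an $\varepsilon$-dense set. Then $W^s(f^{-n}(x))$ is $3\varepsilon$-dense for every $x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:general}]
Suppose that neither strong foliation is minimal. By Lemma~\ref{l:nosqueeze} both $f$ and $f^{-1}$ squeeze. By Lemma~\ref{l:squeeze} neither foliation is dynamically minimal. After passing to an iterate, there are an $f$-minimal $u$-lamination $\Lambda\ne M$ and an $f$-minimal $s$-lamination $\Lambda'\ne M$. By Lemma~\ref{l:nest}, and replacing $f$ by $f^{-1}$ if needed, $\Lambda'\subset\Lambda$. So the invariant set
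\[
Z=\{z\in M : W^s(z)\subset\Lambda\}
\]
is nonempty. We claim that, in the coordinates at $z\in Z$,
\begin{align}\label{e:joint}
\Delta(w,v) &= 0 \qquad\text{for } w\in W^u_{r_0}(z),\ v\in W^s_{r_0}(z).
\end{align}
A similar sweeping argument appears in \cite[Section~4]{CP}. Suppose $\Delta(w,v)>0$; the other sign is treated in the same way. Let $x$ be obtained from $w$ by slightly decreasing the center coordinate. Then $\Delta(x,v)>0$, while $\Delta(x,z)=\Delta(x,w)<0$ by \eqref{e:delta}. Both inequalities hold for an open set of points $x$. For each of these, $\Delta(x,\cdot)$ vanishes somewhere on the connected set $W^s_{r_0}(z)\subset\Lambda$, so that $x\in W^s(\Lambda)$. But no point of $W^s(\Lambda)$ has a dense forward orbit. This contradiction proves \eqref{e:joint}, and the theorem holds with any stable leaf in $Z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:one}]
Suppose that neither foliation is minimal and continue with the above notation. We show that $Z$ is a union of unstable leaves. Since $Z$ is also a union of stable leaves and $\emptyset\ne Z\ne M$, this contradicts accessibility.

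If $\dim E^u=1$, call two unstable segments equivalent if there is a homeomorphism between them that moves points a bounded distance along stable leaves. We use the following consequence of \eqref{e:joint}.
\begin{enumerate}[label=($*$)]
\item\label{i:star} For $L>0$ there is $\delta(L)>0$ so that for $z\in Z$, $w\in W^u_L(z)$ and $w'\in W^s_{\delta(L)}(w)$, there is $z'\in W^s(z)$ with $w'\in W^u(z')$. If $\dim E^u=1$, the unstable segments $[z,w]$ and $[z',w']$ are equivalent.
\end{enumerate}
First let $L=r_0$. The map $v\mapsto W^s_{loc}(w)\cap W^u_{loc}(v)$ is continuous on $W^s_{r_0}(z)$ and changes the stable coordinate by less than $r_0/20$. By Brouwer's theorem its image contains $W^s_{r_0/4}(w)$. This gives $z'$, and $x\mapsto W^s_{loc}(x)\cap W^u_{loc}(z')$ gives the equivalence. The general case reduces to this one by a fixed number of backward iterates, as $Z$ is invariant. The same proof works in the universal cover.

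Fix $z\in Z$ and $w\in W^u(z)$. It suffices to show that $W^s(w)\subset W^u(W^s(z))$, since the latter set lies in $\Lambda$.

Assume \ref{i:gps} and work in the universal cover. For $w'\in W^s(w)$ put $z'=W^s(z)\cap W^{cu}(w')$ and $P(w')=W^u(z')\cap W^{cs}(w)$. The map $P$ is continuous, because the intersections are unique and transverse. Its set of fixed points is $W^s(w)\cap W^u(W^s(z))$. This set is thus closed in $W^s(w)$. It contains $w$ and is open by \ref{i:star}, so it is all of $W^s(w)$.

Now assume \ref{i:qi}, and let $L_0$ bound the lengths of iterates of center arcs of length one. We proceed in three steps.\\

\noindent{\em Step 1}. There is $K_1$ with the following property. If $\Theta:I\to I'$ is a continuous injection between unstable segments with $x\in W^c_{L_0}(W^s_1(\Theta(x)))$ for all $x \in I$, then
\begin{align}\label{e:length}
|I| &\le K_1|I'|+1.
\end{align}
By injectivity it suffices to bound $|\Theta(I)|$ from below when $|I|=1$. If there were no such bound, a limit of these segments $I$ would be an unstable segment of length one inside a single center stable leaf. This is impossible, as a leaf meets a transversal in a countable set.\\

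\noindent{\em Step 2}. There is $K_2$ so that all unstable segments $I,I'\subset\Lambda$ of length one satisfy
\begin{align}\label{e:growth}
|f^n(I)| &\le K_2|f^n(I')|,\qquad n\ge0.
\end{align}
Take $\rho>0$ and cover $\Lambda$ by finitely many open sets $O_i$ that meet it, both so small that for $x,x'\in O_i$ the center stable holonomy $\Theta$ maps $W^u_\rho(x)$ into $W^u_{1/4}(x')$, with $y\in W^c_1(W^s_1(\Theta(y)))$ for all $y$. Let $x\in I\cap O_i$. By Lemma~\ref{l:return} there is $j\le n_0$, with $n_0$ independent of $I'$ and $i$, so that $f^j(I')\supset W^u_{1/4}(x')$ for some $x'\in O_i$. Applying \eqref{e:length} to $f^n\Theta f^{-n}$ gives
\[
|f^n(W^u_\rho(x))|\le K_1|f^{n+j}(I')|+1\le\left(K_1\|Df\|^{n_0}+1\right)|f^n(I')|.
\]
A bounded number of discs $W^u_\rho(x)$ cover $I$, and \eqref{e:growth} follows.\\

\noindent{\em Step 3}. Let $I=[z,w]$, let $I'\subset\Lambda$ be equivalent to $I$, and fix an unstable segment $I_0\subset\Lambda$ of length one. For large $n$, Step~1 applies to the induced homeomorphism from $f^n(I')$ to $f^n(I)$. With \eqref{e:growth} this gives
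\[
\frac{|I'|-1}{K_2}\,|f^n(I_0)|\le|f^n(I')|\le K_1|f^n(I)|+1\le K_1K_2(|I|+1)\,|f^n(I_0)|+1.
\]
So all segments in $\Lambda$ that are equivalent to $I$ have length at most some constant $L$. Any point of $W^s(w)$ is reached from $w$ in finitely many steps of size at most $\delta(L)$ along this leaf. At each step \ref{i:star} applies and yields a segment $[z',w']\subset\Lambda$ equivalent to $I$, with $z'\in W^s(z)\subset Z$. Hence $W^s(w)\subset W^u(W^s(z))$, which completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACW} A. Avila, S. Crovisier, A. Wilkinson. Minimality of strong foliations of Anosov and partially hyperbolic diffeomorphisms. arXiv:2504.01085.

\bibitem{BB} D. Bohnet, C. Bonatti. Partially hyperbolic diffeomorphisms with a uniformly compact center foliation: the quotient dynamics. \emph{Ergodic Theory Dynam. Systems} 36 (2016).

\bibitem{BD} C. Bonatti, L. J. D\'iaz. Persistent nonhyperbolic transitive diffeomorphisms. \emph{Ann. of Math.} 143 (1996).

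\bibitem{BDU} C. Bonatti, L. J. D\'iaz, R. Ures. Minimality of strong stable and unstable foliations for partially hyperbolic diffeomorphisms. \emph{J. Inst. Math. Jussieu} 1 (2002).

\bibitem{Brin} M. Brin. Topological transitivity of one class of dynamical systems and flows of frames on manifolds of negative curvature. \emph{Funct. Anal. Appl.} 9 (1975).

\bibitem{BHHTU} K. Burns, F. Rodriguez Hertz, M. A. Rodriguez Hertz, A. Talitskaya, R. Ures. Density of accessibility for partially hyperbolic diffeomorphisms with one-dimensional center. \emph{Discrete Contin. Dyn. Syst.} 22 (2008).

\bibitem{BW} K. Burns, A. Wilkinson. On the ergodicity of partially hyperbolic systems. \emph{Ann. of Math.} 171 (2010).

\bibitem{CP} S. Crovisier, R. Potrie. Robust transitivity versus trapping regions for partially hyperbolic diffeomorphisms. arXiv:2607.04496.

\bibitem{GS} S. Gan, Y. Shi. $C^r$-closing lemma for partially hyperbolic diffeomorphisms with 1D-center bundle. \emph{Invent. Math.} 230 (2022).

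\bibitem{GM} N. Guelman, S. Martinchich. Uniqueness of minimal unstable lamination for discretized Anosov flows. arXiv:2007.02088.

\bibitem{HP} A. Hammerlindl, R. Potrie. Pointwise partial hyperbolicity in three-dimensional nilmanifolds. \emph{J. Lond. Math. Soc.} 89 (2014).

\bibitem{HPS} M. W. Hirsch, C. C. Pugh, M. Shub. \emph{Invariant manifolds}. Lecture Notes in Mathematics 583, Springer, 1977.

\bibitem{Hom} A. J. Homburg. Atomic disintegrations for partially hyperbolic diffeomorphisms. arXiv:1610.00491.

\bibitem{KT} S. Kryzhevich, S. Tikhomirov. Partial hyperbolicity and central shadowing. \emph{Discrete Contin. Dyn. Syst.} 33 (2013).

\bibitem{LT} D. Li, D. Turaev. Persistence of heterodimensional cycles. \emph{Invent. Math.} 236 (2024).

\bibitem{Mar} S. Martinchich. Global stability of discretized Anosov flows. \emph{J. Mod. Dyn.} 19 (2023).

\bibitem{PSW} C. Pugh, M. Shub, A. Wilkinson. H\"older foliations. \emph{Duke Math. J.} 86 (1997).

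\bibitem{PS} E. R. Pujals, M. Sambarino. A sufficient condition for robustly minimal foliations. \emph{Ergodic Theory Dynam. Systems} 26 (2006).

\bibitem{Rob} R. C. Robinson. Generic properties of conservative systems. \emph{Amer. J. Math.} 92 (1970).

\bibitem{HHU} F. Rodriguez Hertz, M. A. Rodriguez Hertz, R. Ures. Some results on the integrability of the center bundle for partially hyperbolic diffeomorphisms. \emph{Fields Inst. Commun.} 51 (2007).

\bibitem{HU} J. Rodriguez Hertz, R. Ures. On the three-legged accessibility property. arXiv:1805.03848.

\bibitem{SW} Y. Shi, X. Wang. $C^r$-chain closing lemma for certain partially hyperbolic diffeomorphisms. \emph{Ergodic Theory Dynam. Systems} 44 (2024).

\bibitem{TZ} M. Tsujii, Z. Zhang. Perturbation of the time-1 map of a generic volume-preserving 3-dimensional Anosov flow. arXiv:2604.18891.

\bibitem{Yang} J. Yang. Entropy along expanding foliations. \emph{Adv. Math.} 389 (2021).

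\end{thebibliography}

\end{document}
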